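\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\pd}{\partial}
\newcommand{\dmu}{\,\mathrm{d}\mu}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tS}{\widetilde{\Sigma}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
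\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{outline}{Outline of the paper}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\begin{document}

\title[Spectrum and multiplicity of Allen--Cahn hypersurfaces]
{Spectrum and multiplicity of Allen--Cahn minimal hypersurfaces in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hiesmayr bounded the Jacobi spectrum of an Allen--Cahn limit-interface from below by the spectra of the approximating solutions. We show that the bound persists when each component of the interface is counted as often as its multiplicity. When the solutions have bounded index, we also show that every component of multiplicity at least two is stable and carries a positive Jacobi field, on its double cover if it is one-sided. Both results hold in every ambient dimension $n+1\geq3$ and allow singular limits. Multiplicity one follows for metrics of positive Ricci curvature in all dimensions, and for generic metrics in dimension eight. For general sequences of bounded index this was known up to dimension seven.
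\end{abstract}

\maketitle

\section{Introduction}

Let $M^{n+1}$ be a closed Riemannian manifold with $n\geq2$, and let $W$ be a double-well potential. By the work of Hutchinson--Tonegawa \cite{HT}, solutions $u_i$ of the Allen--Cahn equation
\begin{equation}\label{eq:AC}
\eps_i^2\Delta u_i=W'(u_i),\qquad \eps_i\to0,
\end{equation}
with bounded energy concentrate along a stationary integral varifold $V$. If their Morse indices are bounded, then $V$ is smooth outside a set of dimension at most $n-7$ \cite{TW,Gua,Hie}. Such solutions are supplied by the min-max constructions of Guaraco \cite{Gua} and Gaspar--Guaraco \cite{GG}.

Hiesmayr \cite{Hie} proved that the eigenvalues of the scalar Jacobi operator of $\reg V$ are at least the upper limits of those of $u_i$. An index bound therefore passes to two-sided limits. Gaspar \cite{Gas} treated one-sided limits, and Le \cite{Le} had earlier treated Euclidean limits of multiplicity one. These bounds count each component of $\reg V$ once, and do not restrict its multiplicity.

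The multiplicity was first controlled by Chodosh--Mantoulidis \cite{CM}. For $n+1=3$ and bounded index, they showed that a multiple component carries a positive Jacobi field. This is impossible if the metric is bumpy or has positive Ricci curvature. Their conclusion was extended to dimension four by Florit-Simon--Serra \cite{FSS}, and recently to $n+1\leq7$, for even $W$, by Liu--Luo--Wang--Wei--Wei--Wu \cite{LLW}. These proofs rest on pointwise estimates for the transition layers. The relevant second-order estimates \cite{WW} and sheeting theorem \cite{LLW} are limited to ambient dimension at most ten. In arbitrary dimension, multiplicity one was known for strictly stable smooth limits \cite{GMN}, and for the one-parameter min-max solutions in positive Ricci curvature \cite{Bel}. Our results have the following consequence.

\begin{cor*}
Let $V$ be the limit of solutions of \eqref{eq:AC} on $M$ with bounded energy and index. Suppose that $\Ric_M>0$ and $n\geq2$ is arbitrary, or that $n+1=8$ and the metric is generic. Then $\reg V$ is two-sided and has multiplicity one.
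\end{cor*}

To state the main result, replace each component $\Sigma$ of $\reg V$, of multiplicity $m_\Sigma$, by $m_\Sigma$ copies of itself if it is two-sided, and by $m_\Sigma/2$ copies of its two-sided double cover otherwise. Let $\hat\lambda_p$ be the Jacobi eigenvalues of the resulting manifold, and $\lambda_p^i$ the eigenvalues of $-\Delta+\eps_i^{-2}W''(u_i)$.

\begin{thm*}
Let $n\geq2$, and let $V$ be the limit of solutions of \eqref{eq:AC} on $M$ with bounded energy.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\hat\lambda_p\geq\limsup_{i\to\infty}\lambda_p^i$ for all $p$.
\item If $\ind u_i\leq k$, then every component with $m_\Sigma\geq2$ is stable and carries a positive Jacobi field, after passing to its double cover if it is one-sided.
\item If $\ind u_i\leq k$, then $\sum_\Sigma m_\Sigma\ind\Sigma\leq k$.
\end{enumerate}
\end{thm*}

For a connected two-sided limit of multiplicity $m$, part (i) says $\lambda_p\geq\limsup\lambda^i_{mp}$, whereas \cite{Hie} gives $\lambda_p\geq\limsup\lambda^i_p$. We are not aware of an earlier version of (i) in any dimension.

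We prove no pointwise estimates for the layers. Instead we show that a level set of $u_i$ contains $m_\Sigma$ graphs over the complement of a set of small \emph{capacity} in $\Sigma$. Their mean curvature is $O(\eps_i)$ in $L^1$, and the gap $D$ between two of them is much larger than $\eps_i$. Testing the equation for $D$ against $\phi^2/D$ then gives the stability inequality for $\Sigma$.

\begin{rem*}
Several ingredients come from earlier work. The tangential stability inequality is due to Tonegawa \cite{Ton}, and was related to the set where a solution is far from one-dimensional in \cite{FSS,LLW}. Lemma~\ref{lem:bad} and Proposition~\ref{prop:L1} are Riemannian variants of Euclidean estimates in \cite[Section~2]{LLW}, where the operator $\cM$ below also appears. Discarding the steep part of a stable hypersurface goes back to Schoen--Simon \cite{SS}, and the logarithmic test is classical \cite{FCS}. Section~\ref{sec:jacobi} reproves, in our setting, a form of the theorem of Guaraco--Marques--Neves \cite{GMN}. The new steps are the capacity decomposition (Proposition~\ref{prop:sheets}) and its uses in Sections~\ref{sec:spec} and~\ref{sec:stab}.
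\end{rem*}

\begin{rem*}
Some spectral hypothesis is needed in (ii), by the examples of \cite{dPKWY}. On a non-compact component of $\reg V$, a positive Jacobi field says no more than stability. We therefore do not obtain generic multiplicity one for $n+1\geq9$.
\end{rem*}

\begin{outline}
Section~\ref{sec:statement} gives the definitions and the local form of the theorem. Section~\ref{sec:prelim} constructs the graphs, and Section~\ref{sec:proof} proves the theorem and its corollary. Two computations are deferred to the appendices.
\end{outline}

\section{Limit-interfaces, stability and statement of the main theorem}\label{sec:statement}

Throughout, $U\subset M$ is open. The potential $W\geq0$ is smooth and has exactly three critical points, all non-degenerate: two zeros at $\pm1$ and a local maximum between them. It need not be even. The function $G=\sqrt{2W}$ is smooth on $[-1,1]$, with simple zeros at the endpoints. Put $\sigma=\int_{-1}^1G$, and let $\HH$ solve $\HH'=G(\HH)$, $\HH(0)=0$.

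\subsection{The limit varifold}
We always assume the following.
\begin{enumerate}[label=(\Alph*)]
\item $u_i\colon U\to[-1,1]$ solves \eqref{eq:AC}.
\item $\sup_i\int_U\frac{\eps_i}{2}|\nabla u_i|^2+\eps_i^{-1}W(u_i)<\infty$.
\end{enumerate}
The bound $|u_i|\leq1$ is automatic when $U=M$. For other $U$ it is slightly more than the uniform bound assumed in \cite{Hie}. Define varifolds by
\[
V^i(\phi)=\sigma^{-1}\int_{\{\nabla u_i\neq0\}}\eps_i|\nabla u_i|^2\,\phi(x,\nabla u_i(x)^\perp).
\]

\begin{thm}[\cite{HT}; see \cite{Gua} for manifolds]\label{thm:HT}
Along a subsequence, $V^i$ converges to a stationary integral varifold $V$, and $\frac{\eps_i}{2}|\nabla u_i|^2-\eps_i^{-1}W(u_i)\to0$ in $L^1_{\mathrm{loc}}$. On each component of $U\setminus\spt\|V\|$, the $u_i$ converge locally uniformly to $1$ or to $-1$. The multiplicity of $V$ is odd almost everywhere on the reduced boundary between these two phases, and even almost everywhere else.
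\end{thm}

Let $\reg V$ be the set of points near which $\spt\|V\|$ is a smooth embedded hypersurface, and let $\sing V$ be the rest of the support. Each component $\Sigma$ of $\reg V$ has constant multiplicity $m_\Sigma$. By Theorem~\ref{thm:HT}, $m_\Sigma$ is even if $\Sigma$ is one-sided.

\subsection{The Jacobi spectrum with multiplicity}
Let $\tS$ be the space of unit normals of $\Sigma$. It is a double cover of $\Sigma$, with deck involution $\iota$. On any cover of $\Sigma$ put
\[
q=|A_\Sigma|^2+\Ric_M(N,N),\qquad B(\phi)=\int|\nabla\phi|^2-q\phi^2,
\]
where $N$ is a unit normal. A \emph{Jacobi field} on $\tS$ is a solution of $\Delta\phi+q\phi=0$, and $\tS$ is \emph{stable} if $B\geq0$ on $C_c^\infty(\tS)$. The Morse index $\ind\Sigma$ is the index of $B$ on the $\iota$-odd functions in $C_c^\infty(\tS)$.

\begin{defn}
For $m=m_\Sigma$, let $\widehat\Sigma$ be the quotient of $\tS\times\{1,\dots,m\}$ by $(x,j)\sim(\iota x,m+1-j)$. Let $\widehat V$ be the disjoint union of the $\widehat\Sigma$.
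\end{defn}

This is the manifold described in the introduction. For open $\Omega\subset U$ and $p\geq1$ set
\[
\hat\lambda_p(\Omega)=\inf_E\max_{\phi\in E\setminus0}\frac{B(\phi)}{\int\phi^2},\qquad
\lambda_p^i(\Omega)=\inf_E\max_{\psi\in E\setminus0}\frac{\int|\nabla\psi|^2+\eps_i^{-2}W''(u_i)\psi^2}{\int\psi^2}.
\]
Here $E$ runs over the $p$-dimensional subspaces of $C_c^\infty(\widehat V|_\Omega)$ and of $C_c^\infty(\Omega)$ respectively. Functions on $\reg V$ lift to $\widehat V$, so $\hat\lambda_p(\Omega)$ is at most the $p$-th scalar Jacobi eigenvalue used in \cite{Hie}.

\subsection{Statement of the main theorem}
Our last hypothesis is the following.
\begin{enumerate}[label=(\Alph*),start=3]
\item There are $k,\Lambda\geq0$ with $\lambda^i_{k+1}(U)\geq-\Lambda$ for all $i$.
\end{enumerate}
The case $\Lambda=0$ is the bound $\ind u_i\leq k$.

\begin{thmA}
Let $n\geq2$, let $(u_i)$ satisfy \textup{(A)} and \textup{(B)}, and let $V^i\rightharpoonup V$.
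\begin{enumerate}[label=\textup{(\roman*)}]
\item $\hat\lambda_p(\Omega)\geq\limsup_{i\to\infty}\lambda_p^i(\Omega)$ for all open $\Omega\subset U$ and all $p$.
\item If \textup{(C)} holds and $m_\Sigma\geq2$, then $\tS$ is stable and carries a positive Jacobi field.
\item If $\ind u_i\leq k$ for all $i$, then $\sum_\Sigma m_\Sigma\ind\Sigma\leq k$.
\end{enumerate}
\end{thmA}

A metric is \emph{bumpy} if no closed immersed minimal hypersurface has a non-zero Jacobi field.

\begin{corB}
Suppose in addition that $U=M$ and $\sup_i\ind u_i<\infty$. Then every component of $\reg V$ is two-sided and has multiplicity one in each of the following cases:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Ric_M>0$;
\item the metric is bumpy and $\sing V=\emptyset$;
\item $n+1=8$ and the metric belongs to a certain $C^\infty$-generic set.
\end{enumerate}
In particular, if $M$ is connected and $\Ric_M>0$, then each Almgren--Pitts width $\omega_p(M)$ is the area, counted without multiplicity, of a two-sided minimal hypersurface of index at most $p$ whose singular set has dimension at most $n-7$.
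\end{corB}

\section{Preliminary results}\label{sec:prelim}

We omit the index $i$. Limits and the symbol $o(1)$ refer to $i\to\infty$. Inequalities are asserted for large $i$, with constants $c,C>0$ independent of $i$.

\subsection{Basic identities}
From now on $G,G',G''$ and $W''$ are evaluated at $u$ unless an argument is given. Put
\[
\mu=\eps^{-1}\cH^{n+1},\qquad\rho=\eps|\nabla u|,\qquad w=G-\rho,\qquad P=\tfrac12(\rho^2-G^2).
\]
Where $\rho>0$, let $\nu=\nabla u/|\nabla u|$, and let $H=\Div\nu$ be the mean curvature of the level sets. Integrands involving $\nu$ are zero where $\rho=0$. The equation gives
\begin{equation}\label{eq:gradP}
\nabla P=\rho^2(\nabla_\nu\nu-H\nu),\qquad\text{so}\qquad|\nabla P|^2=\rho^4\big(|\nabla_\nu\nu|^2+H^2\big).
\end{equation}
Let $L=\Delta-\eps^{-2}W''$ and $Q(\phi,\psi)=\int\langle\nabla\phi,\nabla\psi\rangle+\eps^{-2}W''\phi\psi\dmu$, and write $Q(\psi)=Q(\psi,\psi)$. For Lipschitz $f$ and $\phi$, with $\phi$ compactly supported,
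\begin{equation}\label{eq:product}
Q(f\phi)=\int f^2|\nabla\phi|^2\dmu+Q(f,f\phi^2).
\end{equation}
For $\ell<1$ let $\cK_\ell=\{|u|\leq\ell\}$.

\begin{lem}\label{lem:basic}
On compact subsets of $U$ we have $\rho+\eps^2|\nabla^2u|\leq CG$, $\int G\dmu\leq C$, and $G(u(x))\leq CG(u(y))$ whenever $\dist(x,y)\leq2\eps$. Consequently
\begin{equation}\label{eq:tail}
\int_{\{|u|>\ell\}}(\rho^2+G^2)\dmu\leq C(1-\ell).
\end{equation}
On compact subsets of $U\setminus\spt\|V\|$ we have $G\leq e^{-c/\eps}$.
\end{lem}

\begin{proof}
The non-negative functions $f=1\pm u$ solve equations $\eps^2\Delta f=a_\pm(u)f$ with $a_\pm$ smooth, and $G$ is comparable to their minimum. Harnack's inequality and Schauder estimates at scale $\eps$ give the pointwise bounds. Near the well where $f$ vanishes we have $a_\pm\geq c$, so the maximum principle gives the exponential decay. Finally $-uW'(u)\geq cG-CG^2$, and for a cutoff $\phi$,
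\[
-\int uW'(u)\phi\dmu=\int\rho^2\phi\dmu-\frac{\eps^2}{2}\int u^2\Delta\phi\dmu\leq C.\qedhere
\]
\end{proof}

Where $\rho>0$, Bochner's formula reads
\begin{equation}\label{eq:bochner}
L\rho=\rho\big(|\nabla\nu|^2+\Ric_M(\nu,\nu)\big).
\end{equation}
Let $C_0=\sup|\Ric_M|$, and identify a function $f$ with the measure $f\mu$. Applying Bochner's formula to $(\rho^2+\theta^2)^{1/2}$ and letting $\theta\to0$ shows that
\[
\kappa:=L\rho+C_0\rho\ \geq\ \rho|\nabla\nu|^2
\]
is a non-negative Radon measure. Thus $\int\psi\dd\kappa=-Q(\rho,\psi)+C_0\int\rho\psi\dmu$ for compactly supported Lipschitz $\psi$. Since $W'=GG'$ and $W''=G'^2+GG''$, we also have
\begin{equation}\label{eq:LG}
\eps^2LG=-G''(G+\rho)w.
\end{equation}
Set $\cM=-\eps^2\Delta+\Theta$, where $\Theta=W''-G''(G+\rho)$. Then $\Theta\geq c-CG$ on compact sets, and
\begin{equation}\label{eq:Mw}
\cM w=\eps^2(\kappa-C_0\rho).
\end{equation}
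With $w_-=\max\{-w,0\}$, Kato's inequality gives
\begin{equation}\label{eq:kato}
\cM|w|\leq\eps^2(\kappa+C_0\rho),\qquad\cM w_-\leq C_0\eps^2\rho.
\end{equation}
Appendix~\ref{app:ode} provides a smooth function $\Psi$ on $[-1,1]$ such that
\begin{equation}\label{eq:Psi}
0\leq\Psi(u)\leq CG,\qquad\cM\Psi(u)=G^2+O(G|w|).
\end{equation}

\subsection{Stability in a tubular neighbourhood}\label{sec:tube}
For the rest of this section assume that $\lambda^i_{k+1}(\Omega)\geq-\Lambda$ for all $i$, where $\Omega\subset U$ is open. Take a countable basis of balls in $\Omega$. Pass to a subsequence along which, for each ball, the inequality $\lambda^i_1\geq-\Lambda$ is eventually true or eventually false. It cannot be false on $k+1$ disjoint balls. Hence, outside a set $\cP$ of at most $k$ points, every point of $\Omega$ lies in a ball on which it is eventually true.

Fix a component $\Sigma$ of multiplicity $m$, and an $\iota$-invariant open set $X\Subset\tS$ whose closure lies over $\Omega\setminus\cP$. For small $\delta$, the normal exponential map is a double cover from the tube $\cT=X\times(-\delta,\delta)$ onto an open subset of $\Omega\setminus\cP$, and only $\{z=0\}$ is mapped into $\spt\|V\|$. Its deck involution is $\iota(x,z)=(\iota x,-z)$. We pull everything back to $\cT$, and write $\pi\colon\cT\to X$ for the projection. The same holds for a slightly larger tube, so estimates proved on compact subsets may be used on all of $\cT$. We do this without further comment.

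For a partition of unity $\sum\chi_r^2=1$ we have $Q(\psi)=\sum Q(\chi_r\psi)-\int\psi^2\sum|\nabla\chi_r|^2\dmu$. Therefore
\begin{equation}\label{eq:semi}
Q(\psi)\geq-C\int\psi^2\dmu
\end{equation}
for all Lipschitz $\psi$ with compact support in $\cT$.

Put $t=\langle\nu,\pd_z\rangle$ and $s=\sqrt{1-t^2}$. By Theorem~\ref{thm:HT},
\begin{equation}\label{eq:conv}
\rho^2\mu\rightharpoonup m\sigma\,\cH^n|_{\{z=0\}},\qquad\int_\cT\big(\rho^2s^2+\rho^2z^2+w^2\big)\dmu\to0.
\end{equation}
We use finitely many charts $(x^1,\dots,x^n)$ of $\tS$, and set $x^0=z$. Statements involving coordinates are meant on compact subsets of each chart. The indices $a,b,c$ run from $1$ to $n$, and $l$ runs from $0$ to $n$. Let
\[
v_l=\eps\pd_lu=\rho\nu_l,\qquad v'=(v_1,\dots,v_n).
\]
Then $\nu_0=t$, and the Euclidean norm $|v'|$ is comparable to $\rho s$. We write $\pd\nu$ for the matrix of partial derivatives of the $\nu_l$, so that $|\pd\nu|\leq C(1+|\nabla\nu|)$.

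In these coordinates $\Delta=\pd_z^2+g^{bc}\pd_b\pd_c+\Gamma^l\pd_l$, with $\Gamma^0=\Delta z$. Minimality and the Riccati equation give $\Gamma^0=0$ and $\pd_z\Gamma^0=-q$ on $\{z=0\}$. Differentiating \eqref{eq:AC}, we get
\begin{equation}\label{eq:Lv}
-Lv_r=(\pd_rg^{bc})\,\pd_bv_c+(\pd_r\Gamma^l)\,v_l\qquad(0\leq r\leq n).
\end{equation}
Finally put $\cS=\sum_a|\nabla v_a|^2-\big|\nabla|v'|\big|^2\geq0$. Almost everywhere,
\begin{equation}\label{eq:lagrange}
|v'|^2\cS=\sum_{a<b}|v_a\nabla v_b-v_b\nabla v_a|^2.
\end{equation}

\begin{lem}\label{lem:tangential}
We have $\int_\cT\rho^2|\nabla\nu|^2\dmu\leq C$ and $\int\cS\dmu\to0$.
\end{lem}

\begin{proof}
For a cutoff $\phi$, \eqref{eq:product} and \eqref{eq:semi} with $\psi=\rho\phi$ give $\int\rho\phi^2\dd\kappa\leq C$. This proves the first bound. Now let $\phi$ be supported over a chart. Since $\pd_bv_c=\pd_cv_b$,
\[
2v_a\pd_bv_c=\pd_b(v_av_c)+\pd_c(v_av_b)-\pd_a(v_bv_c).
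\]
So \eqref{eq:product}, \eqref{eq:Lv} and an integration by parts give $|Q(v_a\phi)|\leq C\int\rho|v'|\dmu$, which tends to zero by \eqref{eq:conv}. By \eqref{eq:semi},
\[
\int\cS\phi^2\dmu=\sum_aQ(v_a\phi)-Q(|v'|\phi)\leq o(1)+C\int|v'|^2\phi^2\dmu\to0.\qedhere
\]
\end{proof}

Let $\beta\in(0,1)$. Call $p\in\cK_\ell$ \emph{good} if, for some unit vector $e$, the function
\[
y\mapsto u(\exp_p\eps y)-\HH\big(\langle e,y\rangle+\HH^{-1}(u(p))\big)
\]
has $C^2$-norm at most $\beta$ on $\{|y|\leq1/\beta\}$. At a good point
\begin{equation}\label{eq:good}
|w|\leq C\beta,\qquad\eps|\nabla P|\leq C\beta.
\end{equation}
Let $\cB=\cB(\ell,\beta)$ consist of the remaining points of $\cK_\ell$.

\begin{lem}\label{lem:bad}
For fixed $\ell$ and $\beta$, we have $\mu(\cT\cap\{\dist(\cdot,\cB)\leq2\eps\})=o(\eps^2)$.
\end{lem}

\begin{proof}
We claim that $\int_{B(p,\eps)}\cS\dmu\geq c\eps^{n-2}$ for all $p\in\cB$. Otherwise, rescale by $\eps$ about a sequence of counterexamples. A subsequence converges in $C^2_{\mathrm{loc}}$ to a solution $\bar u\colon\RR^{n+1}\to[-1,1]$ of $\Delta\bar u=W'(\bar u)$ with $|\bar u(0)|\leq\ell$. It is stable by \eqref{eq:semi}. The rescaled fields $\pd_a$ become linearly independent constant fields, and the right-hand side of \eqref{eq:lagrange} vanishes for $\bar u$ on the unit ball.

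Hence on some small ball the vector $(\pd_a\bar u)_a$ either vanishes or has constant direction. In both cases $n-1$ independent directional derivatives of $\bar u$ vanish there. They solve the linearised equation, so they vanish everywhere by unique continuation. Thus $\bar u$ is a function on $\RR^2$, where it is again stable, as one sees with product test functions.

Bounded stable solutions on $\RR^2$ are one-dimensional \cite[Theorem~1.1]{FSV}. A one-dimensional solution with values in $[-1,1]$ and $|\bar u(0)|<1$ is heteroclinic, periodic, or equal to the local maximum point of $W$. The last two kinds are unstable. So $\bar u$ is heteroclinic, and the chosen points are eventually good. This contradiction proves the claim.

By the claim and Lemma~\ref{lem:tangential}, a maximal $2\eps$-separated subset of $\cB$ has $o(\eps^{2-n})$ points. The balls of radius $4\eps$ about them cover the set in question, and each has $\mu$-measure at most $C\eps^n$.
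\end{proof}

\subsection{\texorpdfstring{$L^1$}{L1}-bounds for the mean curvature}

\begin{prop}\label{prop:L1}
For each $\ell<1$, we have $\int_{\cT\cap\cK_\ell}|\nabla P|\dmu\leq C_\ell\,\eps$.
\end{prop}

\begin{proof}
Fix a smooth cutoff $0\leq\phi\leq1$, and put
\begin{gather*}
I_1=\eps^{-2}\!\int w^2\phi^2\dmu,\qquad I_2=\eps^{-2}\!\int G^2|w|\phi^2\dmu,\\
I_3=\int G\phi^2\dd\kappa,\qquad I_4=\eps^{-2}\!\int Gw^2\phi^2\dmu.
\end{gather*}
We shall use $|w|+\eps|\nabla G|+\eps|\nabla\Psi(u)|\leq CG$ and $\eps^{-1}\int G|w|\phi\dmu\leq C\sqrt{I_1}$.

Since $\rho\nabla G-G\nabla\rho=G\nabla w-w\nabla G$, an integration by parts gives
\[
Q(G,G\phi^2)=Q(\rho,G\phi^2)+Q(G,w\phi^2)-\int\big(2w\langle\nabla G,\nabla\phi^2\rangle+wG\Delta\phi^2\big)\dmu.
\]
The left-hand side is at least $-C$, by \eqref{eq:product} and \eqref{eq:semi}. The first term on the right is at most $C-I_3$, and the second is at most $CI_4$ by \eqref{eq:LG}. Hence
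\[
I_3\leq C(1+I_4+\sqrt{I_1}).
\]
Next test \eqref{eq:Mw} with $w\phi^2$. As $w\leq G$, $\kappa\geq0$ and $\Theta\geq c-CG$, we get
\[
I_1\leq C(1+I_3+I_4).
\]
Testing the first inequality of \eqref{eq:kato} with $\Psi(u)\phi^2$, and using \eqref{eq:Psi}, gives
\[
I_2\leq C(1+I_3+I_4+\sqrt{I_1}).
\]
Together these yield $I_1+I_2+I_3\leq C(1+I_4)$.

Let $\theta>0$ be small. The set $\{G\leq\theta\}$ contributes at most $\theta I_1$ to $I_4$. The set $\{G>\theta,\ |w|\leq\theta^2\}$ contributes at most $\theta I_2$. By \eqref{eq:good}, the remaining set lies in $\cB(\ell',\beta)$ for some $\ell',\beta$ depending only on $\theta$. It contributes $o(1)$ by Lemma~\ref{lem:bad}. Fixing $\theta$ small, we conclude that $I_1+I_2+I_3\leq C$.

The interior $W^{1,1}$-estimate for the Laplacian, together with \eqref{eq:Mw}, gives
\[
\int_{B(p,\eps)}|\nabla w|\dmu\leq\frac C\eps\int_{B(p,2\eps)}|w|\dmu+C\eps\,(\kappa+C_0\rho\mu)\big(B(p,2\eps)\big).
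\]
If $p\in\cK_\ell$, then $G\geq c_\ell$ on $B(p,2\eps)$. Summing over a cover with bounded overlap, we find that the integral of $|\nabla w|+|w|/\eps$ over $\cT\cap\cK_\ell$ is at most $C_\ell\,\eps(1+I_2+I_3)$. Finally $P=-\frac12w(G+\rho)$, so $|\nabla P|\leq C(|\nabla w|+|w|/\eps)$.
\end{proof}

\begin{cor}\label{cor:strong}
For each $\ell<1$, we have $\int_{\cK_\ell}\rho^2|\pd\nu|^2\dmu\to0$. Moreover $\int\rho^2|\pd\nu|\dmu\to0$.
\end{cor}

\begin{proof}
By Appendix~\ref{app:normal}, almost everywhere on $\{\rho>0\}$,
\begin{equation}\label{eq:pointwise}
\rho|\pd\nu|\leq C\big(\sqrt{\cS}+|\nabla P|/\rho+\rho s+\rho|z|\big).
\end{equation}
Take $\beta$ small depending on $\ell$, so that $\rho\geq c_\ell$ at good points. By \eqref{eq:good} and Proposition~\ref{prop:L1}, the integral of $|\nabla P|^2/\rho^2$ over the good points is at most $C_\ell\beta$. The other terms of \eqref{eq:pointwise} tend to zero in $L^2(\mu)$, by Lemma~\ref{lem:tangential} and \eqref{eq:conv}. On $\cB$ we use $\rho|\pd\nu|\leq C/\eps$ and Lemma~\ref{lem:bad}. Letting $\beta\to0$ proves the first assertion.

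For the second, the Cauchy--Schwarz inequality, Lemma~\ref{lem:tangential} and \eqref{eq:tail} bound the contribution of $\{|u|>\ell\}$ by $C\sqrt{1-\ell}$. Now let $\ell\to1$.
\end{proof}

\subsection{Sheets away from a set of small capacity}

\begin{prop}\label{prop:sheets}
For large $i$ there are a level $\tau\in(-\frac12,\frac12)$, an open set $O\subset X$, a locally Lipschitz function $\eta\colon X\to[0,1]$ supported in $O$, and smooth functions $f_1<\dots<f_m$ on $O$ whose graphs lie in $\{u=\tau\}$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\int_X|\nabla\eta|^2\to0$ and $\cH^n(\{\eta\neq1\})\to0$.
\item $\sup_O(|f_j|+|\nabla f_j|)\to0$, and $\inf_O(f_{j+1}-f_j)/\eps\to\infty$.
\item The mean curvature $H_j$ of the graph of $f_j$ satisfies $\int_O|H_j|\leq C\eps$.
\item The signs $\varsigma_j$ of $v_0$ on the graphs alternate with $j$. At the points $(x,f_j(x)+\eps y)$, both $\rho$ and $\varsigma_jv_0$ equal $\HH'(\varsigma_jy+\HH^{-1}(\tau))+o(1)$, uniformly for $x\in O$ and bounded $y$.
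\item $O$ and $\eta$ are $\iota$-invariant, and $f_j\circ\iota=-f_{m+1-j}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a cutoff and a level.} Fix $\ell\geq\frac12$, and take $\beta$ so small that $\rho\geq G/2$ at good points. On $\cK_\ell$ define the Lipschitz function
\[
\chi=\min\big\{1,(\eps^{-1}\dist(\cdot,\cB)-1)_+\big\}\cdot\min\big\{1,(2-s^2/\beta^2)_+\big\}.
\]
Its support consists of good points with $s^2\leq2\beta^2$. Lemma~\ref{lem:bad}, Corollary~\ref{cor:strong}, \eqref{eq:conv} and Theorem~\ref{thm:HT} give
\begin{equation}\label{eq:chi}
\int_{\cK_\ell}|\nabla\chi|^2\dmu\to0,\qquad\mu(\cK_\ell\cap\{\chi<1\})\to0,\qquad\sup_{\cK_\ell}|z|\to0.
\end{equation}
By a diagonal argument, \eqref{eq:chi} still holds with $\ell=\ell_i\to1$ and $\beta=\beta_i\to0$ chosen to converge slowly. We make this choice.

On $\cK_{1/2}\cap\spt\chi$ we have $\rho\geq c$, and so $|H|\leq C|\nabla P|$ by \eqref{eq:gradP}. Apply Proposition~\ref{prop:L1} on $\cK_{1/2}$. The coarea formula and Sard's theorem then provide a regular value $\tau\in(-\frac12,\frac12)$ such that $S=\cT\cap\{u=\tau\}$ satisfies
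\begin{equation}\label{eq:level}
\begin{gathered}
\cH^n(S)\leq C,\qquad\int_{S\cap\spt\chi}|H|\leq C\eps,\\
\int_S|\nabla^S\chi|^2\to0,\qquad\cH^n(S\cap\{\chi<1\})\to0.
\end{gathered}
\end{equation}
Near $\spt\chi$, the hypersurface $S$ is locally a graph with slope $o(1)$. By compactness, over a small neighbourhood of any $x\in X$ the set $S\cap\spt\chi$ lies in finitely many such graphs.

Let $\chi_{(1)}(x)\geq\chi_{(2)}(x)\geq\cdots$ be the positive values of $\chi$ on $S\cap\pi^{-1}(x)$, listed with repetition and followed by zeros. Put $\mathfrak n=\sum_r\chi_{(r)}$. These functions are locally Lipschitz. The area formula and \eqref{eq:level} give
\begin{equation}\label{eq:order}
\sum_r\int_X|\nabla\chi_{(r)}|^2\leq C\int_S|\nabla^S\chi|^2\to0,\qquad\int_X|\nabla\mathfrak n|\leq C\int_S|\nabla^S\chi|\to0.
\end{equation}

\emph{Step 2: $\mathfrak n\to m$ in $L^1$.} Let $\sigma_\ell=\int_{-\ell}^\ell G$. Define $F(r)=\mathbf 1_{\{r>\tau\}}-\sigma_\ell^{-1}\int_{-\ell}^rG$ for $|r|\leq\ell$, and $F=0$ elsewhere. Then $|F|\leq1$ and $F(\pm\ell)=0$. On each vertical line, $F(u)\chi\sgn v_0$ is a compactly supported function of bounded variation, so its derivative has total integral zero. Hence
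\[
\Big|\mathfrak n(x)-\frac1{\sigma_\ell\,\eps}\int G\chi|v_0|\dd z\Big|\leq\int|\pd_z\chi|\dd z,
\]
where both integrals are over $\cK_\ell\cap\pi^{-1}(x)$. The integral over $X$ of the right-hand side is at most $C\eps\int_{\cK_\ell}|\nabla\chi|\dmu$. This tends to zero by \eqref{eq:chi}, since $\mu(\cT)\leq C/\eps$.

By \eqref{eq:conv}, \eqref{eq:tail} and \eqref{eq:chi}, $\mathbf 1_{\cK_\ell}G\chi|v_0|-\rho^2\to0$ in $L^1(\mu)$. Thus $\mathfrak n\rightharpoonup m$ as measures on $X$. Poincar\'e's inequality on small balls and \eqref{eq:order} improve this to convergence in $L^1$.

\emph{Step 3: the graphs.} Over each point of the open set $\{\chi_{(m)}-\chi_{(m+1)}>\frac12\}$, exactly $m$ points of $S$ have $\chi>\frac12$, and all others have $\chi<\frac12$. These $m$ points form smooth graphs $f_1<\dots<f_m$, on which the signs of $v_0$ are locally constant. Let $O$ be the union of those components of this open set on which the signs alternate. Put
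\[
\eta=\big(4(\chi_{(m)}-\chi_{(m+1)})-3\big)_+\ \text{ on }O,\qquad\eta=0\ \text{ elsewhere}.
\]
Then $\eta$ is locally Lipschitz, and $\int|\nabla\eta|^2\to0$ by \eqref{eq:order}.

Outside $\pi(S\cap\{\chi<1\})$, which has measure $o(1)$, the value $\mathfrak n(x)$ is the number of solutions of $u(x,\cdot)=\tau$, and all these solutions are simple. By Step~2 this number is $m$ outside a further set of measure $o(1)$. At the remaining points the signs alternate and $\eta=1$. This proves (a).

The graphs consist of good points with $s^2\leq2\beta_i^2$, and vertical lines are geodesics. This gives (d). In particular, for each fixed $R$, the function $u(x,\cdot)$ is eventually strictly monotone within distance $R\eps$ of $f_j(x)$, and (b) follows. Part (c) is contained in \eqref{eq:level}, and (e) holds because $u$ and $\chi$ are $\iota$-invariant.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

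\subsection{Spectrum of \texorpdfstring{$V$}{V}: proof of (i)}\label{sec:spec}
We may assume that $\limsup_i\lambda_p^i(\Omega)>-\infty$. Pass to a subsequence realising this upper limit. Section~\ref{sec:tube} then applies with $k=p-1$. We first work in one tube $\cT$, and build test functions that move each sheet separately.

Fix $\alpha\in(0,\frac12)$, and put $\sigma_\alpha=(1-\alpha)^2\sigma$. Let $0\leq h\leq1$ be an even function in $C_c^\infty(-\delta,\delta)$ which equals $1$ near $0$. Define
\[
\Xi=(|v_0|-\alpha\rho)_+,\qquad T(x)=\eps^{-1}\int h(z)^2\,\Xi(x,z)^2\dd z.
\]
With $f_0=-\delta$ and $f_{m+1}=\delta$, define on $O\times(-\delta,\delta)$
\[
\Xi_j=(\varsigma_jv_0-\alpha\rho)_+\mathbf 1_{\{f_{j-1}<z<f_{j+1}\}}\qquad(1\leq j\leq m).
\]
Because the signs alternate, $\Xi_j$ vanishes near the neighbouring graphs, and so is locally Lipschitz. For the same reason the sets $\{\Xi_j>0\}$ are pairwise disjoint, and $\Xi_j=\Xi$ on the $j$-th set. Define $T_j$ like $T$, with $\Xi_j$ in place of $\Xi$, and set $T_j=0$ outside $O$.

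\begin{claim}\label{cl:T}
We have $T\to m\sigma_\alpha$ and $T_j\to\sigma_\alpha$ in $L^1(X)$. Moreover $\int_{\{T>0\}}|\nabla T|^2/T\leq C_\alpha$.
\end{claim}

\begin{proof}
By \eqref{eq:conv}, $T\rightharpoonup m\sigma_\alpha$ as measures. Proposition~\ref{prop:sheets}(b),(d) and $\int\HH'^2=\sigma$ give $T_j\geq\sigma_\alpha-o(1)$ uniformly on $O$. Since $\sum T_j\leq T$ and $\cH^n(X\setminus O)\to0$, the first assertion follows.

On $\{\Xi>0\}$ we have $|t|>\alpha$. There put $p_a=\nu_a/t$ and $Y_a=\pd_a-p_a\pd_z$. As $Y_a\perp\nu$, we have $Y_a\rho=\rho\langle\nabla_\nu\nu,Y_a\rangle$. Hence $|Y_a\Xi|\leq C_\alpha\rho(1+|\nabla\nu|)$. Also $|p_a|\leq C_\alpha$ and $|\pd_zp_a|\leq C_\alpha(1+|\nabla\nu|)$. Now
\[
\pd_a(h^2\Xi^2)=h^2Y_a(\Xi^2)-\Xi^2\pd_z(h^2p_a)+\pd_z(h^2p_a\Xi^2).
\]
The function $p_a\Xi^2$ extends by zero to a Lipschitz function, so the last term integrates to zero in $z$. By the Cauchy--Schwarz inequality,
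\[
|\nabla T|^2\leq C_\alpha T\cdot\eps^{-1}\int\rho^2(1+|\nabla\nu|^2)\dd z.
\]
Lemma~\ref{lem:tangential} concludes the proof.
\end{proof}

Fix $R>m\sigma+2$. Let $\vartheta=1$ where $T\leq R$, let $\vartheta=2-\log T/\log R$ where $R\leq T\leq R^2$, and let $\vartheta=0$ elsewhere. Put $\zeta=\eta\vartheta$. By Claim~\ref{cl:T} and Proposition~\ref{prop:sheets}(a), $\zeta\to1$ in measure, and
\begin{equation}\label{eq:zeta}
\int_XT|\nabla\zeta|^2\leq2R^2\int_X|\nabla\eta|^2+\frac{C_\alpha}{(\log R)^2}=o(1)+\frac{C_\alpha}{(\log R)^2}.
\end{equation}

A compactly supported function $\phi$ on the part of $\widehat\Sigma$ over $X/\iota$ is a tuple $(\phi_1,\dots,\phi_m)$ of functions on $X$ with $\phi_j\circ\iota=\phi_{m+1-j}$. To it we associate
\[
\psi=\sum_j\Xi_j\Phi_j,\qquad\Phi_j=h\zeta\phi_j.
\]
This function is Lipschitz, compactly supported in $\cT$, $\iota$-invariant and linear in $\phi$.

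\begin{claim}\label{cl:Q}
Uniformly for $\phi$ in a bounded subset of a finite-dimensional space of smooth tuples,
\begin{align*}
\int\psi^2\dmu&=\sigma_\alpha\sum_j\int_X\phi_j^2+o(1),\\
Q(\psi)&\leq\sigma_\alpha\sum_jB(\phi_j)+C\alpha+\frac{C_\alpha}{\log R}+o(1),
\end{align*}
where $C$ is independent of $\alpha$ and $R$, and $C_\alpha$ is independent of $R$.
\end{claim}

\begin{proof}
By Claim~\ref{cl:T} and \eqref{eq:conv}, $h^2\zeta^2\Xi_j^2\mu\rightharpoonup\sigma_\alpha\cH^n|_{\{z=0\}}$. This gives the first assertion. Together with \eqref{eq:zeta}, it also gives
\begin{equation}\label{eq:main-term}
\int\Xi_j^2\big(|\nabla\Phi_j|^2-q\Phi_j^2\big)\dmu\leq\sigma_\alpha B(\phi_j)+\frac{C_\alpha}{\log R}+o(1),
\end{equation}
and shows that $\Xi_j\nabla\Phi_j$ is bounded in $L^2(\mu)$.

By disjointness, $Q(\psi)=\sum Q(\Xi_j\Phi_j)$. The function $\Xi_j$ is smooth where it is positive. In \eqref{eq:product}, replace $\Xi_j\Phi_j^2$ by $(\Xi_j-\theta)_+\Phi_j^2$, integrate by parts, and let $\theta\to0$. This gives
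\[
Q(\Xi_j\Phi_j)=\int\Xi_j^2|\nabla\Phi_j|^2\dmu-\int_{\{\Xi_j>0\}}\Phi_j^2\,\Xi_jL\Xi_j\dmu.
\]
On $\{\Xi_j>0\}$ we have $\Xi_j=\varsigma_jv_0-\alpha\rho$. So by \eqref{eq:Lv} and \eqref{eq:bochner},
\begin{multline*}
-\Xi_jL\Xi_j=-q\,\Xi_j^2+\varsigma_j(\pd_zg^{bc})\,\Xi_j\pd_bv_c\\
+O\big(\rho^2(s+|z|)\big)+O\big(\alpha\rho^2(1+|\nabla\nu|^2)\big).
\end{multline*}
The two error terms contribute $o(1)$ and at most $C\alpha$, by \eqref{eq:conv} and Lemma~\ref{lem:tangential}.

For the remaining term, write $\Xi_j=\rho(|t|-\alpha)$ and $v_c=\rho\nu_c$. The derivatives of $\rho$ cancel in $\Xi_j\pd_bv_c-v_c\pd_b\Xi_j$, so
\[
\Xi_j\pd_bv_c=\tfrac12\pd_b(\Xi_jv_c)+O(\rho^2|\pd\nu|).
\]
The last term contributes $o(1)$ by Corollary~\ref{cor:strong}. We integrate the first by parts, using a partition of unity subordinate to the charts. Its contribution is at most
\[
C\|v'\|_{L^2(\mu)}\big(1+\|\Xi_j\nabla\Phi_j\|_{L^2(\mu)}\big)=o(1).
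\]
The claim now follows from \eqref{eq:main-term}.
\end{proof}

Let $\lambda>\hat\lambda_p(\Omega)$. Choose a $p$-dimensional space $E\subset C_c^\infty(\widehat V|_\Omega)$ on which the Rayleigh quotient of $B$ is less than $\lambda$. Points have zero capacity since $n\geq2$, so we may assume that the elements of $E$ vanish near the preimage of $\cP$. Their supports lie over finitely many components of $\reg V$, and we choose tubes about these with disjoint images in $\Omega$.

The invariant functions $\psi$ descend to $\Omega$. In passing to the quotient, all the integrals in Claim~\ref{cl:Q} are halved. Summing over the tubes, we obtain a linear map from $E$ to the compactly supported Lipschitz functions on $\Omega$. By Claim~\ref{cl:Q} it is injective for large $i$, and
\[
\limsup_{i\to\infty}\lambda_p^i(\Omega)\leq\lambda+C\alpha+C_\alpha/\log R.
\]
Let $R\to\infty$, then $\alpha\to0$, and then $\lambda\downarrow\hat\lambda_p(\Omega)$. This proves (i).

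\subsection{Stability of multiple components: first part of (ii)}\label{sec:stab}
Assume (C) and $m=m_\Sigma\geq2$, and apply Section~\ref{sec:tube} with $\Omega=U$. Since points have zero capacity, it suffices to show that $B(\phi_0)\geq0$ for $\phi_0\in C_c^\infty(X)$, with $X$ as in that section.

Write the volume element of $\cT$ as $J\dd x\dd z$, so that $J=1-\frac12qz^2+O(z^3)$. The area of the graph of $f$ is $\int\mathcal F(x,f,\mathrm df)$, where
\[
\mathcal F(x,z,\xi)=J(x,z)\big(1+g^{ab}(x,z)\xi_a\xi_b\big)^{1/2}.
\]
The Hessian of $\mathcal F$ in $(z,\xi)$ at the origin is the quadratic form $|\xi|^2-qz^2$. Let $\mathsf B_x$ be the average of this Hessian along the segment from $(f_1,\mathrm df_1)$ to $(f_2,\mathrm df_2)$. By Proposition~\ref{prop:sheets}(b), $\mathsf B$ differs from $|\xi|^2-qz^2$ by $o(1)$, uniformly on $O$.

Put $D=f_2-f_1>0$. Subtracting the first variation formulae of the two graphs gives
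\begin{equation}\label{eq:gap}
\Big|\int_O\mathsf B\big((D,\mathrm dD),(\psi,\mathrm d\psi)\big)\Big|\leq C\int_O(|H_1|+|H_2|)|\psi|
\end{equation}
for Lipschitz $\psi$ with compact support in $O$. Take $\phi=\eta\phi_0$ and $\psi=\phi^2/D$, and let $\xi=\mathrm d\phi-\phi\,\mathrm d\log D$. Since $\mathsf B$ is symmetric, we have the pointwise identity
\[
\mathsf B\big((\phi,\mathrm d\phi),(\phi,\mathrm d\phi)\big)=\mathsf B\big((0,\xi),(0,\xi)\big)+\mathsf B\big((D,\mathrm dD),(\psi,\mathrm d\psi)\big).
\]
The first term on the right is non-negative for large $i$. By \eqref{eq:gap} and Proposition~\ref{prop:sheets}(b),(c), the integral of the second is at least $-C\eps/\inf_OD$, which tends to zero. By Proposition~\ref{prop:sheets}(a), $\phi\to\phi_0$ in $H^1$, so the integral of the left-hand side tends to $B(\phi_0)$. Hence $B(\phi_0)\geq0$, and $\tS$ is stable.

\subsection{Jacobi fields and index: end of (ii), and (iii)}\label{sec:jacobi}
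If $\Sigma$ is not compact, then stability yields a positive Jacobi field in the usual way \cite{FCS}. One solves the Dirichlet problem with boundary value $1$ on an exhaustion of each component of $\tS$, normalises at a point, and applies Harnack's inequality.

Suppose that $\Sigma$ is compact. Let $\varphi>0$ be a first eigenfunction on $\tS$, so that $\Delta\varphi+q\varphi=-\lambda\varphi$ with $\lambda\geq0$. We must rule out $\lambda>0$. We work in the full tube $\tS\times(-\delta,\delta)$, with $h$ as in Section~\ref{sec:spec}. The following claim does not use \eqref{eq:semi}, so the points of $\cP$ cause no difficulty.

\begin{claim}\label{cl:height}
If $\lambda>0$, then $\int h\,z^2\rho^2\dmu\leq C\eps^2$ for small $\delta$.
\end{claim}

\begin{proof}
By Lemma~\ref{lem:basic}, $G$, $\rho$, $w$ and $P$ are exponentially small where $h\neq1$. The contributions of that region below are therefore $o(\eps^2)$.

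Bounded entire solutions satisfy Modica's inequality $|\nabla\bar u|^2\leq2W(\bar u)$ \cite{Mod}. Rescaling thus gives $\sup w_-\to0$. Since $\Theta\geq c-CG$, we can fix $A$ such that $\Theta+AG^2\geq c'>0$. By \eqref{eq:Psi}, $\cM(1+A\Psi(u))\geq c'/2$ on $\{w<0\}$ for large $i$. Test the second inequality of \eqref{eq:kato} with $h(1+A\Psi(u))$, and use $\int\rho\dmu\leq C$. We obtain
\begin{equation}\label{eq:Pplus}
\int hP_+\dmu\leq C\int hw_-\dmu\leq C\eps^2.
\end{equation}

The tensor $\eps^2\,\mathrm du\otimes\mathrm du-\frac12(\rho^2+G^2)g$ is divergence-free. Hence every compactly supported vector field $Z$ satisfies
\begin{equation}\label{eq:stress}
\int\rho^2\Div_{\nu^\perp}Z\dmu=\int P\Div Z\dmu.
\end{equation}
Let $Y=-\nabla\log\varphi$, extended to the tube independently of $z$. Then $\Div_{\tS}Y=q+\lambda+|Y|^2$. Put $Z_0=z\pd_z+z^2Y$, and let $\pd_z^\top$ be the projection of $\pd_z$ to $\nu^\perp$, which has length $s$. We have
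\begin{align*}
\Div_{\nu^\perp}(z\pd_z)&=s^2-qz^2+O\big(|z|(s^2+z^2)\big),\\
\Div_{\nu^\perp}(z^2Y)&=2z\langle\pd_z^\top,Y\rangle+z^2(q+\lambda+|Y|^2)+O\big(|z|(s^2+z^2)\big).
\end{align*}
The main terms add up to $|\pd_z^\top+zY|^2+\lambda z^2\geq c(s^2+z^2)$. So for small $\delta$ we have $\Div_{\nu^\perp}Z_0\geq cz^2$, and also $0\leq\Div Z_0\leq2$. The claim follows from \eqref{eq:stress} with $Z=hZ_0$, together with \eqref{eq:Pplus}.
\end{proof}

Now apply Proposition~\ref{prop:sheets} to any non-empty admissible $X$. By (b), $\max\{|f_1|,|f_2|\}/\eps\to\infty$ uniformly on $O$. By (a) and (d), it follows that $\eps^{-2}\int hz^2\rho^2\dmu\to\infty$. In view of Claim~\ref{cl:height} we must have $\lambda=0$, so $\varphi$ is a positive Jacobi field. This proves (ii).

For (iii), part (i) gives $\hat\lambda_{k+1}(U)\geq0$, so $B$ has index at most $k$ on $\widehat V$. A component of multiplicity one is two-sided and has $\widehat\Sigma=\Sigma$. Every other component has index zero by (ii). This completes the proof of Theorem~A. \qed

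\subsection{Multiplicity one: proof of Corollary B}
One-sided components have even multiplicity, so it suffices to exclude $m_\Sigma\geq2$. By \cite[Theorem~A]{Hie}, $\sing V$ has dimension at most $n-7$, and is empty if $n\leq6$.

(a) We have $\cH^{n-2}(\sing V)=0$, and $\|V\|(B_r)\leq Cr^n$ by monotonicity. Hence there are Lipschitz functions $0\leq\phi_r\leq1$ on $M$ which vanish near $\sing V$, tend to $1$ almost everywhere on $\reg V$, and satisfy $\int|\nabla\phi_r|^2\dd\|V\|\to0$. If $m_\Sigma\geq2$, insert their lifts into the stability inequality on $\tS$. This gives $\int_{\tS}q\leq0$, contradicting $\Ric_M>0$.

(b) Here $\tS$ is a closed immersed minimal hypersurface, so it has no positive Jacobi field.

(c) Li--Wang \cite{LW} prove that, for a $C^\infty$-generic metric on a closed $8$-manifold, every embedded locally stable minimal hypersurface of finite area whose singular set is $\cH^5$-null is smooth. Here locally stable means stable in a neighbourhood of each point of $M$.

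The hypersurface $\reg V$ is locally stable. Indeed, suppose it were unstable in every ball about some point. The unstable variations can be cut off near that point, which produces infinitely many with disjoint supports. This contradicts Theorem~A(iii). Thus $\sing V=\emptyset$ for a generic metric. Bumpy metrics are also generic \cite{Whi}, so (b) applies.

For the last assertion take $W(r)=(1-r^2)^2/4$. For each $p$ and all small $\eps$, Gaspar--Guaraco \cite{GG} construct a solution of index at most $p$ whose energy is the $p$-th phase transition width. By Dey \cite{Dey}, these energies converge to $\sigma\omega_p(M)$. A limit varifold therefore has mass $\omega_p(M)$, and we apply (a) and Theorem~A(iii). \qed

\appendix

\section{An auxiliary one-dimensional equation}\label{app:ode}

We construct the function $\Psi$ of \eqref{eq:Psi}. Let $r_0=\sigma^{-1}\int_{-1}^1rG(r)\dd r$, and put
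\[
\Upsilon(r)=\int_{-1}^r(r_0-r')G(r')\dd r',\qquad\Psi=\Upsilon/G.
\]
The function $\Upsilon$ is positive on $(-1,1)$ and has double zeros at $\pm1$. Hence $\Psi$ is smooth on $[-1,1]$, and $0\leq\Psi\leq CG$. Moreover
\[
-G^2\Psi''-GG'\Psi'+(G'^2-GG'')\Psi=-G\Upsilon''+G'\Upsilon'=-G^2(\Upsilon'/G)'=G^2.
\]
We have $\eps^2\Delta\Psi(u)=\Psi''\rho^2+GG'\Psi'$ and $\Theta=G'^2-GG''+G''w$. Therefore
\[
\cM\Psi(u)=G^2+\Psi''(G+\rho)w+G''\Psi w=G^2+O(G|w|).
\]

\section{Derivatives of the unit normal}\label{app:normal}

We prove \eqref{eq:pointwise}. Work at a point where $\rho>0$, and let $\mathsf M$ be the symmetric bilinear form with entries $\pd_l\pd_ru/|\nabla u|$. For a vector $Z$, let $\pd_Z\nu$ be the covector with components $Z(\nu_l)$. Then $(\pd_Z\nu)(Y)=\mathsf M(Z,Y)$ for $Y\perp\nu$. Differentiating $\nu_0^2+g^{ab}\nu_a\nu_b=1$ gives $(\pd_Z\nu)(\nu)=O(s^2|Z|)$. So it suffices to bound $\mathsf M(Z,Y)$ for unit vectors $Z$ and $Y$ with $Y\perp\nu$.

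Let $\Pi=\nu^\perp\cap\pd_z^\perp$, which has codimension at most one in $\nu^\perp$. If $Y\in\Pi$, then $Y^av_a=0$ and $\rho\,\mathsf M(Z,Y)=Y^aZ(v_a)$. Where $v'\neq0$, the quantity $\cS$ is the squared norm of the component of $(\nabla v_a)_a$ orthogonal to $v'$. Almost everywhere on $\{v'=0\}$ we have $\nabla v_a=0$. Thus, almost everywhere,
\begin{equation}\label{eq:B1}
\rho|\mathsf M(Z,Y)|\leq C\sqrt{\cS}\qquad(Y\in\Pi).
\end{equation}
Expressing the covariant Hessian through Christoffel symbols gives
\[
\mathsf M=\nabla^2u/|\nabla u|-t\nabla^2z+O(s).
\]
Since $\nabla^2z(\pd_z,\cdot)=0$ and $\Delta z=O(z)$, it follows that
\begin{equation}\label{eq:B2}
\mathsf M(\nu,Y)=\langle\nabla_\nu\nu,Y\rangle+O(s)\quad(Y\perp\nu),\qquad\operatorname{tr}_{\nu^\perp}\mathsf M=H+O(s+|z|).
\end{equation}
If $\Pi\neq\nu^\perp$, let $e\in\nu^\perp$ be a unit vector orthogonal to $\Pi$. By symmetry, the only entries not covered by \eqref{eq:B1} are $\mathsf M(\nu,e)$ and $\mathsf M(e,e)$. The first is controlled by the first identity in \eqref{eq:B2}, and the second by the trace identity together with \eqref{eq:B1}. Now \eqref{eq:pointwise} follows from \eqref{eq:gradP}.

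\end{document}
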